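\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\dist}[1]{\left\lVert#1\right\rVert_{\T}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Erd\H{o}s--Szekeres problem]{A proof of superpolynomial growth in the Erd\H{o}s--Szekeres problem}
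\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the maximum modulus of $P(z)=\prod_{i=1}^n(1-z^{k_i})$ on the
unit circle grows faster than every power of $n$, uniformly in the positive
integers $k_1,\dots,k_n$. More precisely, it is at least
$\exp((\log n)^{4/3-o(1)})$; the earlier lower bounds have order $\sqrt n$.
We deduce this from an estimate for a mean value: if no exponent occurs more
than $B$ times, then
\[
 \int_0^1\bigl|\log|P(e^{2\pi ix})|\bigr|\dd x
 \ge\frac{c\,(\log n)^2}{\sqrt B\,(\log\log n)^{14}} .
\]
For distinct exponents this is best possible apart from the power of
$\log\log n$. The logarithm of $|P|$ is a sum of dilates of one exponential
sum. We separate the dilates by exact sampling on finite subgroups, using
cutoffs that respect the ordering of the frequencies, and apply the
McGehee--Pigno--Smith construction to all of them simultaneously. It follows
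that such products cannot give solutions of polynomial size to the
Prouhet--Tarry--Escott problem.
\end{abstract}

\maketitle

\section{Historical introduction and main results}\label{sec:intro}

In 1959, Erd\H{o}s and Szekeres~\cite{ES} asked how small a product of $n$
binomials can be on the unit circle. For positive integers $k_1,\dots,k_n$,
with repetitions allowed, put
\begin{equation}\label{eq:product}
 P(z)=\prod_{i=1}^n(1-z^{k_i}),\qquad
 \cE(n)=\inf_{k_1,\dots,k_n}\ \max_{|z|=1}|P(z)| .
\end{equation}
They proved that $\cE(n)\ge\sqrt{2n}$ and $\log\cE(n)=o(n)$.
Their lower bound holds for every nonzero integer polynomial with a zero of
order $n$ at $1$. The product form is expected to force much more, namely
\begin{equation}\label{eq:problem}
 \frac{\log\cE(n)}{\log n}\longrightarrow\infty\qquad(n\to\infty).
\end{equation}
Proving~\eqref{eq:problem} is the task singled out in Borwein's statement of
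the Erd\H{o}s--Szekeres problem~\cite[Chapter~13]{Borwein}.

The two sides of the problem have developed very differently. The upper bound
for $\log\cE(n)$ was reduced to $O(n^{1/2}\log n)$ by Atkinson~\cite{Atkinson},
to $O(n^{1/3}(\log n)^{4/3})$ by Odlyzko~\cite{Odlyzko}, and to
$O(n^{1/3}\log n)$ by Kolountzakis~\cite{Kolountzakis}. In 1996, Belov and
Konyagin~\cite{BK} reached
\begin{equation}\label{eq:BK}
 \log\cE(n)=O\bigl((\log n)^4\bigr).
\end{equation}
On the other side, Bourgain and Chang~\cite{BC} obtained strong lower bounds
under additional hypotheses, for instance when the exponents include a large
dissociated set. For arbitrary exponents, the best earlier result known to us
is the inequality
\begin{equation}\label{eq:Tang}
 \cE(n)\ge2\sqrt n ,
\end{equation}
proved by Tang~\cite{Tang} in 2025. We establish~\eqref{eq:problem} in the
following form.

\begin{theorem}[Superpolynomial growth]\label{thm:main}
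For all sufficiently large $n$,
\[
 \cE(n)\ge\exp\left(\frac{(\log n)^{4/3}}{(\log\log n)^{10}}\right).
\]
\end{theorem}

We do not exhibit a point at which $|P|$ is large. Since $\log|P|$ has mean
zero, it is enough to bound the mean of its absolute value from below. Write
$\T=\R/\Z$, $e(x)=e^{2\pi ix}$, and
\[
 \Phi(x)=-\log|P(e(x))|,\qquad f(x)=\sum_{i=1}^ne(k_ix).
\]
Let $B$ be the largest number of times that an integer occurs among
$k_1,\dots,k_n$.

\begin{theorem}[Lower bound for the mean]\label{thm:mean}
There are absolute constants $c>0$ and $n_0$ such that every
product~\eqref{eq:product} with $n\ge n_0$ satisfies
\begin{equation}\label{eq:mean}
 \int_\T|\Phi(x)|\dd x\ge\frac{c\,(\log n)^2}{\sqrt B\,(\log\log n)^{14}} .
\end{equation}
\end{theorem}

The left side is also at least $B/2$, and Theorem~\ref{thm:main} follows on
combining the two estimates.

The reason to expect two logarithms is the expansion
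\begin{equation}\label{eq:expansion}
 \Phi(x)=\re\sum_{m\ge1}\frac{f(mx)}m .
\end{equation}
Littlewood's conjecture, proved by Konyagin~\cite{Konyagin} and by McGehee,
Pigno, and Smith~\cite{MPS}, gives $\norm f_1\ge c\log n$. If the dilates
in~\eqref{eq:expansion} lived on disjoint sets, the harmonic series would
supply a second logarithm. The difficulty is that they may cancel. With
unrestricted real coefficients they can do so, as M\"obius inversion
of~\eqref{eq:expansion} shows.

Our strategy shares some features with Ohrysko's proof of Kahane's conjecture on the
Wiener algebra~\cite{Ohrysko}. There, exact sampling on a finite subgroup
produces a family of exponential sums controlled by one norm. A cutoff of
bounded cost is arranged so that it leaves undisturbed the coefficients at one
end of the frequency ordering, and a Littlewood-type inequality is then summed
over the family. Here the family consists of the dilates $f(rx)$, where $r$
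has a few large prime factors. Sampling on cosets of the subgroup of order $r$
shows that the relevant parts of these dilates occupy almost disjoint sets.
We isolate those sets by cutoffs that have only nonnegative frequencies. As a
result, the test function for $f(rx)$ meets an earlier dilate $f(mx)$, $m<r$,
only through a final segment of $f$ of the same size as the one being tested.
At that size, integrality of the coefficients excludes cancellation. We need
the test functions of~\cite{MPS} themselves, and not just the resulting
inequality.

Several other ingredients have precedents. M\"obius sifting of a sum of
dilates was used by Bourgain~\cite{Bourgain}. The reduction to small exponents
follows the plan of Bedert's dense model theorem~\cite{BedertSF}, and rests on
a dimension bound going back to Zygmund and Pichorides (see~\cite{BedertSF},
and~\cite{BC} for products). The additive energy of segments was exploited by
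Bloom and Green~\cite{BG}, and a covering of the large values of $f$ by
progressions appears in the work of Alsalem~\cite{Alsalem}. The starting
point of Section~\ref{sec:small} is Bedert's use of the inequality
$|f|\le|f|*|f|$ for idempotents~\cite{BedertC}.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:log} collects the basic properties of $\Phi$ and reduces the
size of the exponents. Section~\ref{sec:tools} contains the sampling lemma,
the lemma on outer functions, and the quoted results from additive
combinatorics. The cutoffs are built in Section~\ref{sec:geometry}, and
Section~\ref{sec:small} provides the estimate that excludes cancellation.
Theorems~\ref{thm:mean} and~\ref{thm:main} are proved in
Sections~\ref{sec:meanproof} and~\ref{sec:mainproof}. Consequences follow in
Section~\ref{sec:consequences}, and Section~\ref{sec:scope} discusses the
limits of the method.

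\section{The logarithm of the product and reduction of the exponents}\label{sec:log}

\subsection{Basic properties and final segments}

We write $|U|$ for the measure of $U\subset\T$ and also for the size of a
finite set, $\dist x$ for the distance from $x$ to $\Z$, and
$\langle F,G\rangle=\int_\T F\overline G$. All implied constants, and the
constants $c,C>0$, which may change from line to line, are absolute. We always
take $n$ sufficiently large, and every $o(1)$ is uniform in the exponents. Put
\[
 L=\log n,\qquad\lambda=\log\log n,\qquad K=L^5,\qquad Z=n^4 .
\]
Let $a(k)$ be the number of indices $i$ with $k_i=k$, and let $S$ be the
support of $a$. Thus $f(x)=\sum_ka(k)e(kx)$, $\sum_ka(k)=n$, and $B=\max a$.

The Fourier series of $-\log|1-e(x)|$ shows that~\eqref{eq:expansion} holds in
$L^2(\T)$. Suppose that $|b_m|$ is at most the number of divisors of $m$, so
that $b_m\ll m^{1/6}$. Applying Parseval's identity for each exponent
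separately gives
\begin{equation}\label{eq:tail}
 \Bigl\lVert\sum_{m>Z}\frac{b_m}mf(mx)\Bigr\rVert_2\ll nZ^{-1/3}=o(1).
\end{equation}
From~\eqref{eq:expansion} we also read off $\widehat\Phi(0)=0$ and
$2\widehat\Phi(k)=\sum_{m\mid k}a(k/m)/m\ge a(k)$ for $k\ge1$. Therefore
\begin{equation}\label{eq:basic}
 \int_\T\log^+|P(e(x))|\dd x=\tfrac12\norm\Phi_1,\qquad
 1\le B\le2\norm\Phi_1 .
\end{equation}

By a \emph{final segment} of $f$ we mean a sum
$f^X(x)=\sum_{k\ge X}a(k)e(kx)$, where $X$ is a positive integer. In
particular $f^1=f$.

\begin{lemma}\label{lem:segments}
Suppose that $\norm\Phi_1\le2L^2$. Then $B\le K$, and
$\norm{f^X}_1\le\norm{f^X}_{1+1/L}\le K$ for every $X$.
\end{lemma}
\begin{proof}
The first claim follows from~\eqref{eq:basic}. M\"obius inversion gives
\[
 \sum_{d\le Z}\frac{\mu(d)}d\Phi(dx)
 =\re f(x)+\re\sum_{m>Z}\frac{b_m}mf(mx),\qquad
 b_m=\sum_{d\mid m,\ d\le Z}\mu(d).
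\]
Hence $\norm{\re f}_1\ll L^3$ by~\eqref{eq:tail}. Let $p=1+1/L$. Since
$|f|\le n$ and $n^{1-1/p}<3$, we also have $\norm{\re f}_p\ll L^3$. The
function $f^X$ is the projection of $2\re f$ onto the frequencies $k\ge X$. By
the theorem of M.~Riesz~\cite[Chapter~VII]{Zygmund}, this projection has norm
$O(1/(p-1))=O(L)$ on $L^p(\T)$. So $\norm{f^X}_p\ll L^4$.
\end{proof}

\subsection{Passing to smaller exponents}

We shall need to know that the exponents have few prime factors.

\begin{lemma}[Small exponents]\label{lem:model}
Suppose that $\norm\Phi_1\le L^2$. There is a product of the
form~\eqref{eq:product}, with the same $n$ and $B$ and with all exponents at
most $\exp(L^{13})$, whose associated function $\Phi'$ satisfies
$\norm{\Phi'}_1=\norm\Phi_1+o(1)$.
\end{lemma}
\begin{proof}
Let $\{\xi_1,\dots,\xi_d\}$ be a maximal dissociated subset of $S$; dissociated
means that no nontrivial combination with coefficients $0,\pm1$ vanishes.
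Rudin's inequality~\cite[Section~4.5]{TV} states that
$\norm{\sum_ie(\xi_ix)}_q\ll\sqrt{qd}$ for $q\ge2$. With $q=L+1$, H\"older's
inequality and Lemma~\ref{lem:segments} give
\[
 d\le\Bigl\langle f,\sum_ie(\xi_ix)\Bigr\rangle\ll K\sqrt{Ld},
\]
so $d\ll L^{11}$. By maximality, each $k\in S$ equals $v_k\cdot\xi$ for some
$v_k\in\{0,\pm1\}^d$, where $\xi=(\xi_1,\dots,\xi_d)$.

Let $V=\{v\in\Z^d:\norm v_\infty\le n^7\}$ and
$V_0=\{v\in V:v\cdot\xi=0\}$. By Cramer's rule, the space
$V_0^\perp\subset\Q^d$ has a basis of integer vectors with entries at most
$(dn^7)^d$ in modulus. No $v\in V\setminus V_0$ annihilates this space, because
it contains $\xi$. Form a combination of the basis vectors with independent
uniform coefficients from $\{1,\dots,|V|+1\}$. A given $v\in V\setminus V_0$
annihilates it with probability at most $1/(|V|+1)$. So there is
$\xi'\in\Z^d$ with $\log\norm{\xi'}_\infty\ll dL\ll L^{12}$ and
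\begin{equation}\label{eq:relations}
 v\cdot\xi'=0\iff v\cdot\xi=0\qquad(v\in V).
\end{equation}
Replace each exponent $k$ by $|v_k\cdot\xi'|$. Applying~\eqref{eq:relations}
to $v_k$ and to $v_k\pm v_{k'}$, we see that these numbers are positive and
distinct. Thus $n$ and $B$ are unchanged.

Let $\Phi_Z$ and $\Phi_Z'$ be the sums of the terms $m\le Z$
in~\eqref{eq:expansion} for the two products. Both are bounded by $n^2$. By
Jackson's theorem there is a polynomial $\Pi$ of degree at most $n^3$ with
$\Pi(t)=|t|+O(1/n)$ on $[-n^2,n^2]$. We can write
\[
 \Pi(\Phi_Z(x))=\sum_{v\in V}c_v\,e((v\cdot\xi)x),\qquad
 \Pi(\Phi'_Z(x))=\sum_{v\in V}c_v\,e((v\cdot\xi')x)
\]
with the same coefficients $c_v$. These two functions have equal integrals
by~\eqref{eq:relations}. Now apply~\eqref{eq:tail}.
\end{proof}

\section{Sampling, outer functions, and additive structure}\label{sec:tools}

\subsection{Exact sampling}

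Let $\T_m$ be the subgroup of $\T$ of order $m$.

\begin{lemma}\label{lem:sampling}
Suppose that a measurable set $U\subset\T$ contains at most $\theta m$ points
of each coset of $\T_m$. Then, for every $F\in L^1(\T)$,
\[
 \int_U|F(mx)|\dd x\le\theta\norm F_1 .
\]
\end{lemma}
\begin{proof}
The function $F(mx)$ is constant on cosets of $\T_m$. The integral therefore
equals $\int_\T|F(mx)|\,m^{-1}\sum_{y\in\T_m}\one_U(x+y)\dd x$.
\end{proof}

\subsection{Outer functions}

Let $H^\infty$ be the algebra of bounded functions on $\T$ with no negative
frequencies. Multiplication by such a function cannot lower the least
frequency of a trigonometric polynomial. The next lemma is the device
of~\cite{MPS}.

\begin{lemma}\label{lem:outer}
For every bounded measurable $\omega\ge0$ on $\T$, there is
$\mathcal O[\omega]\in H^\infty$ such that $|\mathcal O[\omega]|=\exp(-\omega)$
almost everywhere and $\norm{1-\mathcal O[\omega]}_2\le\sqrt2\norm\omega_2$.
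\end{lemma}
\begin{proof}
Take the outer function $\exp(-\omega-i\widetilde\omega)$, where
$\widetilde\omega$ is the conjugate function. Use
$\norm{\widetilde\omega}_2\le\norm\omega_2$ and the inequality
$|1-\exp(-z)|\le|z|$, valid for $\re z\ge0$.
\end{proof}

\subsection{Sets of large additive energy}

The \emph{energy} of a finite set $A\subset\Z$ is
$\norm{\sum_{k\in A}e(kx)}_4^4$. A \emph{proper progression of rank $d$} is a
set $\{k_0+\sum_{i\le d}\ell_it_i:0\le\ell_i<N_i\}\subset\Z$ with exactly
$N_1\cdots N_d$ elements. We call the $t_i$ its steps and the $N_i$ its side
lengths.

\begin{theorem}\label{thm:additive}
Let $A\subset\Z$ be finite and nonempty, and let $D\ge2$.
\begin{enumerate}
\item[(a)] \textup{(Balog--Szemer\'edi--Gowers~\cite[Section~2.5]{TV}.)} If $A$
has energy at least $|A|^3/D$, then some $A'\subset A$ satisfies
$|A'|\ge D^{-C}|A|$ and $|A'+A'|\le D^C|A'|$.
\item[(b)] \textup{(Pl\"unnecke--Ruzsa~\cite[Section~6.5]{TV}.)} If
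$|A+A|\le D|A|$, then $|3A-2A|\le D^5|A|$.
\item[(c)] \textup{(Sanders~\cite[Theorem~1.1]{Sanders}.)} If $|A+A|\le D|A|$,
then $2A-2A$ contains a proper progression of rank at most $C\log^6(2D)$ and
size at least $\exp(-C\log^7(2D))|A|$.
\end{enumerate}
\end{theorem}

Here $2A$ and $3A$ denote sumsets. We shall take $D$ to be a power of $L$, so
a rank bound polynomial in $D$ would not be sufficient.

\section{Localization of the segments and separation of dilates}\label{sec:geometry}

In this section and the next, we assume that
\begin{equation}\label{eq:normalization}
 \norm\Phi_1\le2L^2,\qquad T:=\max S\le\exp(L^{13}).
\end{equation}
Set
\[
 J=\Bigl\lfloor\frac L{40\lambda}\Bigr\rfloor,\qquad
 M=\exp(L/\lambda^7),\qquad\sigma=M^{-10}.
\]
Note that $K=M^{o(1)}$, $M=n^{o(1)}$, and $K^{3J}\le n^{3/8}$. As $X$
decreases, $\sum_{k\ge X}a(k)$ grows from $0$ to $n$ in steps of at most $K$.
We can therefore choose integers $X_1>\dots>X_J$ with
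\begin{equation}\label{eq:H}
 n^{1/2}K^{3j}\le H_j:=\sum_{k\ge X_j}a(k)\le2n^{1/2}K^{3j}.
\end{equation}
Put $S_j=S\cap[X_j,\infty)$, $f_j=f^{X_j}$, and $u_j=|f_j|$. By
Lemma~\ref{lem:segments} and Parseval's identity,
\begin{equation}\label{eq:u}
 |S_j|\le H_j,\qquad\norm{u_j}_1\le K,\qquad\norm{u_j}_\infty\le H_j,\qquad
 H_j\le\norm{u_j}_2^2\le KH_j .
\end{equation}

\begin{lemma}[Localization]\label{lem:cover}
There is a family $\cC$ of $R$ pairs $(t,\beta)\in\Z\times\T$, with
$1\le R\le K^C$ and $1\le t\le4T$, such that the function
$\rho(y)=\min_{(t,\beta)\in\cC}\dist{ty-\beta}$ satisfies
\begin{equation}\label{eq:cover}
 \int_{\{\rho>\sigma^6\}}u_j^2\le\frac{H_j}K\qquad(1\le j\le J).
\end{equation}
\end{lemma}
\begin{proof}
Fix $j$. We claim that, whenever $\int_Uu_j^2>H_j/K$, there is a pair
$(t,\beta)$ with $1\le t\le4T$ and
\begin{equation}\label{eq:increment}
 \int_{U\cap\{\dist{ty-\beta}\le\sigma^6\}}u_j(y)\dd y\ge K^{-C}.
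\end{equation}
Granting this, start with $U=\T$ and remove such sets one after another. As
$\norm{u_j}_1\le K$, the process stops within $K^{C+1}$ steps. Collecting the
pairs for all $j$ proves the lemma.

To prove the claim, let $b(k)$ be the Fourier coefficients of $f_j\one_U$, so
that $|b|\le K$. By Parseval's identity, $\sum_{k\in S_j}a(k)|b(k)|>H_j/K$.
Each term is at most $K^2$. Hence the set
\[
 A=\{k\in S_j:|b(k)|\ge1/(2K)\}
\]
has at least $H_j/(2K^3)$ elements. H\"older's inequality gives
$|A|\le\norm{f_j}_{4/3}\norm{\sum_{k\in A}e(kx)}_4$, and
$\norm{f_j}_{4/3}^4\le K^3H_j$ by~\eqref{eq:u}. So $A$ has energy at least
$|A|^3/(2K^6)$.

Take $A'\subset A$ from Theorem~\ref{thm:additive}(a), and a proper progression
$\Gamma\subset2A'-2A'$ from part~(c). Its rank is $O(\lambda^6)$, and
$|\Gamma|\ge n^{1/3}$ by~\eqref{eq:H}. Its longest side therefore has length
$N\ge\exp(cL/\lambda^6)\ge M\sigma^{-6}$. Let $t$ be the absolute value of the
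corresponding step, so that $1\le t\le4T$. Summing a geometric series, we see
that $\gamma(y)=|\Gamma|^{-1}|\sum_{k\in\Gamma}e(ky)|$ satisfies
\begin{equation}\label{eq:gamma}
 \gamma\le1,\qquad\gamma(y)\le1/M\quad\text{if }\dist{ty}>\sigma^6 .
\end{equation}

By part~(b), $|A'-\Gamma|\le K^C|A'|$. Since
$\sum_k|A'\cap(k+\Gamma)|=|A'||\Gamma|$, some translate $\Gamma'$ of $\Gamma$
contains at least $K^{-C}|\Gamma|$ elements of $A$. Expanding the square, we
find
\[
 K^{-C}\le\frac1{|\Gamma|}\sum_{k\in\Gamma'}|b(k)|^2
 \le\int_U\int_Uu_j(y)u_j(y')\gamma(y-y')\dd y\dd y' .
\]
Thus $\int_Uu_j(y)\gamma(y-y')\dd y\ge K^{-C}$ for some $y'$.
By~\eqref{eq:gamma}, the points with $\dist{t(y-y')}>\sigma^6$ contribute at
most $K/M$. This gives~\eqref{eq:increment} with $\beta=ty'$.
\end{proof}

For each $(t,\beta)\in\cC$, at most one element of $\T$ of order at most $M^5$
lies within $M^{-11}$ of $\beta$. When it exists, call it $\beta^*$. A prime is
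\emph{exceptional} if it divides $t$ or the order of $\beta^*$ for some
$(t,\beta)\in\cC$. By~\eqref{eq:normalization}, there are at most $RL^{14}$
exceptional primes. Put
\[
 Q=RK^5,\qquad\text{so that}\quad\log Q\ll\lambda .
\]
Call a positive integer \emph{sifted} if all its prime factors exceed $Q$, and
\emph{regular} if moreover none of them is exceptional. Then
\begin{equation}\label{eq:irregular}
 \sum_{\substack{p>Q\\ p\text{ exceptional}}}\frac1p\le L^{-11},\qquad
 \sum_{\substack{m\le Z\text{ sifted}\\ m\text{ not regular}}}\frac1m\ll L^{-10}.
\end{equation}
For $m\ge1$, define
\[
 E_m=\{x\in\T:\rho(\ell x)\le\sigma^2\text{ for some integer }1\le\ell\le M
 \text{ with }m\nmid\ell\}.
\]

\begin{lemma}[Separation on finite subgroups]\label{lem:separation}
If $m\le Z$ is regular, then $E_m$ contains at most $K^{-4}m$ points of each
coset of $\T_m$.
\end{lemma}
\begin{proof}
If $m\nmid\ell$, then $q\nmid\ell$ for one of the at most $6L$ prime powers
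$q=p^\alpha$ exactly dividing $m$. Fix $q$ and $(t,\beta)\in\cC$. A coset of
$\T_m$ is a disjoint union of cosets of $\T_q$. Since $p\nmid t$,
multiplication by $t$ maps each of these bijectively onto a coset $y_0+\T_q$.
Call $(y,\ell)$ a solution if
\[
 y\in y_0+\T_q,\qquad1\le\ell\le M,\qquad q\nmid\ell,\qquad
 \dist{\ell y-\beta}\le\sigma^2 .
\]
It suffices to show that at most $q/Q$ points $y$ occur in solutions, because
$6LR/Q\le K^{-4}$.

Suppose that $q\ge M^4$. For each $\ell$, the last condition defines $\ell$
arcs of total length $2\sigma^2$, and these contain at most $2\sigma^2q+\ell$
points of the coset. The total is at most $2M\sigma^2q+M^2\le q/Q$.

Now suppose that $q<M^4$. We show that for any two solutions $(y,\ell)$ and
$(y',\ell')$ the order of $y-y'$ is not divisible by $q$. All the points $y$
then lie in one coset of $\T_{q/p}$, and $q/p\le q/Q$.

If all solutions have the same $\ell$, then $\ell(y-y')$ belongs to $\T_q$ and
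lies within $2\sigma^2<1/q$ of zero. Hence $\ell(y-y')=0$, and the assertion
follows from $q\nmid\ell$.

Otherwise there are solutions with multipliers $\ell_1\ne\ell_2$. Put
$N=q|\ell_1-\ell_2|\le M^5$. Subtracting the two conditions and multiplying by
$q$ gives $\dist{Ny_0}\le2q\sigma^2$. So $y_0$ is within $2\sigma^2$ of some
$y_0^*\in\T_N$. For any solution $(y,\ell)$, let $y^*=y-y_0+y_0^*\in\T_N$. Then
$\ell y^*$ has order at most $M^5$ and lies within $3M\sigma^2<M^{-11}$ of
$\beta$. Thus $\beta^*$ exists and equals $\ell y^*$. Its order is prime to
$p$, and $q\nmid\ell$, so the order of $y^*$ is not divisible by $q$. Since $q$
is a prime power, this property passes to the differences
$y-y'=y^*-(y')^*$.
\end{proof}

For $1\le r\le M$, let
\[
 \Omega_r=\{x:\rho(rx)\le\sigma^4,\ \text{and }\rho(\ell x)>\sigma^4
 \text{ whenever }1\le\ell\le M,\ r\nmid\ell\}.
\]
If $\Omega_r$ meets $\Omega_{r'}$, then each of $r,r'$ divides the other. Hence
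\begin{equation}\label{eq:Omega}
 \text{the sets $\Omega_r$ are pairwise disjoint, and }
 \Omega_r\subset E_m\text{ if }m\nmid r .
\end{equation}

\begin{lemma}[Analytic cutoffs]\label{lem:cutoff}
For each regular $r\le M$, there is $\kappa_r\in H^\infty$ such that
\begin{gather}
 |\kappa_r|\le2,\qquad|\kappa_r|\le M^{-9}\quad\text{outside }\Omega_r,
 \label{eq:kappa-size}\\
 \int_\T u_j(rx)^2|1-\kappa_r(x)|\dd x\le\frac{2H_j}K\qquad(1\le j\le J).
 \label{eq:kappa-one}
\end{gather}
\end{lemma}
\begin{proof}
For $\delta>0$, let $\nu_\delta(y)=(1-e(y))/(1+\delta-e(y))\in H^\infty$. Since
$\re(1-e(y))\ge0$, the denominator has modulus at least
$\max(\delta,|1-e(y)|)$. Consequently
$|\nu_\delta(y)|\le\min(1,7\dist y/\delta)$ and
$|1-\nu_\delta(y)|\le\delta/\dist y$. Recall that
$|1-\prod z_i|\le\sum|1-z_i|$ when all $|z_i|\le1$. The function
$\cN_\delta(y)=\prod_{(t,\beta)\in\cC}\nu_\delta(ty-\beta)$ lies in $H^\infty$,
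because every $t$ is positive, and satisfies
\begin{equation}\label{eq:notch}
 |\cN_\delta|\le\min(1,7\rho/\delta),\qquad|1-\cN_\delta|\le R\delta/\rho .
\end{equation}
Define
\[
 \kappa_r(x)=\bigl(1-\cN_{\sigma^5}(rx)\bigr)
 \prod_{1\le\ell\le M,\ r\nmid\ell}\cN_{\sigma^3}(\ell x).
\]
Clearly $|\kappa_r|\le2$. Outside $\Omega_r$, either the first factor is at
most $R\sigma$ in modulus or one of the others is at most $7\sigma$. This
proves~\eqref{eq:kappa-size}. From~\eqref{eq:notch} we also obtain
\[
 |1-\kappa_r(x)|\le\one_{\{\rho>\sigma^6\}}(rx)+7\sigma
 +2\cdot\one_{E_r}(x)+MR\sigma .
\]
By~\eqref{eq:cover}, \eqref{eq:u}, and Lemmas~\ref{lem:sampling}
and~\ref{lem:separation}, the integral in~\eqref{eq:kappa-one} is at most
$H_j/K+KH_j(7\sigma+2K^{-4}+MR\sigma)\le2H_j/K$.
\end{proof}

\section{The small values of a final segment}\label{sec:small}

Lemma~\ref{lem:separation} will control the effect of $f(mx)$ on $\Omega_r$
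when $m\nmid r$. It says nothing about proper divisors $m$ of $r$, which are
the subject of this section. Put
\[
 W=\exp(\sqrt B\,\lambda^4),\qquad s=\lceil10\lambda\rceil,\qquad
 \varepsilon=\exp(-500\lambda^2),
\]
and assume, in addition to~\eqref{eq:normalization}, that $W\le M$.

Let $\cR$ consist of all products of at most $s$ distinct nonexceptional primes
$p$ with $W<p\le M^{1/s}$, including the empty product. Since $W>Q$, the
elements of $\cR$ are regular. They are at most $M$, and their divisors belong
to $\cR$. We have
\begin{equation}\label{eq:Sigma}
 1\le\Sigma:=\sum_{r\in\cR}\frac1r\le L,\qquad
 \Sigma\gg\frac{\log M}{s\log W}\gg\frac L{\sqrt B\,\lambda^{12}} .
\end{equation}
To check the second estimate, let $Y=\prod(1+1/p)$ over the permitted primes.
Mertens' theorem and~\eqref{eq:irregular} give
$\log M/(s\log W)\ll Y\ll L$. The products of more than $s$ primes contribute
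at most $2^{-s}\prod(1+2/p)\le2^{-s}Y^2\le Y/2$ to the expansion of $Y$.

The first lemma bounds the small values of $u_j$ by convolutions in which one
factor is small. The Chebyshev polynomial in its proof is the familiar
approximation of the OR function; compare~\cite{NS}.

\begin{lemma}[A majorant]\label{lem:majorant}
Fix $j$, and write $u=u_j$ and $H=H_j$. There are a trigonometric polynomial
$h$ with frequencies in $S_j$ and continuous functions $G_1,G_2\ge0$ such that
\begin{equation}\label{eq:majorant}
 \min(u,H/\sqrt W)\le u*G_1+|h|*G_2 ,
\end{equation}
where $\norm h_1\le M$, $\norm h_2\le2\sqrt H$, and
$\norm{G_1}_2,\norm{G_2}_2\le4\sqrt{\varepsilon KH}$.
\end{lemma}
\begin{proof}
Let $\cT_D$ be the Chebyshev polynomial of degree
$D=\lceil2\sqrt B\log(2/\varepsilon)\rceil$. Then
\[
 \cT_D(1+1/B)\ge\tfrac12\bigl(1+\sqrt{2/B}\bigr)^D
 \ge\tfrac12\exp\bigl(D/(2\sqrt B)\bigr)\ge1/\varepsilon .
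\]
Hence the polynomial
\[
 \Pi(t)=1-\frac{\cT_D(1+(1-t)/B)}{\cT_D(1+1/B)}
\]
satisfies $\Pi(0)=0$ and $|1-\Pi|\le\varepsilon$ on $[1,B]$. Set
\[
 h(x)=\sum_{k\in S_j}\Pi(a(k))e(kx),\qquad
 g(x)=\sum_{k\in S_j}\bigl(1-\Pi(a(k))\bigr)e(kx).
\]
Then $\norm h_2\le2\sqrt H$, and
\begin{equation}\label{eq:reproducing}
 f_j=f_j*h+f_j*g,\qquad\norm g_2\le\varepsilon\sqrt H,\qquad
 \norm{f_j*g}_\infty\le\varepsilon H .
\end{equation}
In the convolution algebra of measures, with unit $\delta_0$, we have
$h=\Pi(f_j)$. The measure $(1+1/B)\delta_0-f_j/B$ has norm at most $2K$. The
recurrence $\cT_{d+1}(t)=2t\cT_d(t)-\cT_{d-1}(t)$ therefore gives
\[
 \norm h_1\le\Lambda:=1+(5K)^D .
\]
Since $\log\Lambda\ll\sqrt B\,\lambda^3$, we have
$\Lambda/\varepsilon^2\le\sqrt W\le M$.

Put $w=|h|$, $v=u*w$, $H'=\varepsilon H/\Lambda$, and
\[
 G_1=|g|,\qquad G_2=\min(u,4\varepsilon H)+2\min(v,H').
\]
Using $\norm u_1\le K$ and $\norm v_1\le K\Lambda$, we get
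$\norm{G_2}_2\le\sqrt{4\varepsilon HK}+2\sqrt{H'K\Lambda}
=4\sqrt{\varepsilon KH}$. It remains to verify~\eqref{eq:majorant} at a given
point $x$. Let $V=\{v>H'\}$.

If $(w*\one_V)(x)>\varepsilon$, then
$(w*G_2)(x)\ge\varepsilon H'\ge H/\sqrt W$, which is enough.

Suppose instead that $(w*\one_V)(x)\le\varepsilon$.
By~\eqref{eq:reproducing} and the bound $u\le H$, every $y\in\T$ satisfies
\[
 u(y)\le\varepsilon H+\int_\T w(z)u(y-z)\dd z
 \le2\varepsilon H+\int_{\{z:\,x-z\notin V\}}w(z)u(y-z)\dd z .
\]
If $u(y)>4\varepsilon H$, then $u(y)$ is at most twice the last integral.
Multiply by $w(x-y)$ and integrate over these $y$. Since
$\int_\T u(y-z)w(x-y)\dd y=v(x-z)$, we obtain
\[
 \int_{\{u>4\varepsilon H\}}u(y)w(x-y)\dd y
 \le2\int_{\{z:\,x-z\notin V\}}w(z)v(x-z)\dd z
 \le2\bigl(w*\min(v,H')\bigr)(x).
\]
Adding the contribution of the remaining $y$ gives $(u*w)(x)\le(w*G_2)(x)$.
Finally, $u\le u*G_1+u*w$ by~\eqref{eq:reproducing}.
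\end{proof}

We now use the fact that a frequency of moderate size is divisible by few
elements of $\cR$. This is the principle behind Gallagher's larger
sieve~\cite{Gallagher}.

\begin{proposition}\label{prop:small}
For $1\le j\le J$,
\[
 \sum_{r\in\cR}\int_\T\min\bigl(u_j(y),H_j/\sqrt W\bigr)\,u_j(ry)\dd y
 \le\frac{H_j}K .
\]
\end{proposition}
\begin{proof}
In the notation of Lemma~\ref{lem:majorant}, let $(F,G)$ be either $(u,G_1)$ or
$(|h|,G_2)$. In both cases $\norm F_1\le M$ and $\norm F_2\le2\sqrt{KH}$. Let
$d(k)$ be the number of $r\in\cR$ dividing $k$. Since $|\widehat u|\le K$,
Parseval's identity gives
\begin{equation}\label{eq:sieve}
 \sum_{r\in\cR}\int_\T(F*G)(y)u(ry)\dd y
 \le K\sum_{k\in\Z}d(k)|\widehat F(k)||\widehat G(k)| .
\end{equation}
We split the last sum into three ranges, noting that always $d(k)\le M$.

The term $k=0$ is at most $M^2\norm G_2\le\sqrt H\norm G_2$.

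If $0<|k|\le nT$, then $k$ has at most $L^{14}-1$ prime factors. Hence
$d(k)\le L^{14s}\le\Delta:=\exp(200\lambda^2)$, and these terms contribute at
most $\Delta\norm F_2\norm G_2$.

Finally, $F$ is the modulus of a trigonometric polynomial of degree at most
$T$. It is therefore Lipschitz, with $\norm{F'}_2\le2\pi T\norm F_2$. So
$\sum_{|k|>nT}|\widehat F(k)|^2\le n^{-2}\norm F_2^2$, and the terms $|k|>nT$
contribute at most $(M/n)\norm F_2\norm G_2$.

Altogether, \eqref{eq:sieve} is
$O(K^2\Delta\sqrt\varepsilon\,H)=O(K^2\exp(-50\lambda^2)H)$, which is less than
$H/(2K)$. Add the two estimates and use~\eqref{eq:majorant}.
\end{proof}

\section{Proof of the lower bound for the mean}\label{sec:meanproof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}]
There is nothing to prove if $\norm\Phi_1>L^2$. Otherwise
Lemma~\ref{lem:model} lets us assume~\eqref{eq:normalization}; since
$\norm\Phi_1\ge1/2$, this changes $\norm\Phi_1$ by a factor $1+o(1)$. If $W>M$,
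then $B>L^2/\lambda^{22}$, and~\eqref{eq:mean} follows from
$\norm\Phi_1\ge B/2$. So we may also assume $W\le M$, and all the results of
Sections~\ref{sec:geometry} and~\ref{sec:small} apply.

\medskip\noindent\emph{The test function.}
For $1\le j\le J$ and $r\in\cR$, let
\[
 U_{j,r}=\{x\in\Omega_r:u_j(mx)>H_j/\sqrt W\text{ for some }m\mid r,\ m<r\}.
\]
For a fixed $m$, the set where $u_j(mx)>H_j/\sqrt W$ has measure at most
$K\sqrt W/H_j$. The sets $\Omega_r$ are disjoint, and a proper divisor $m$ of
$r\in\cR$ satisfies $r\ge mW$. Therefore
\begin{equation}\label{eq:U}
 \sum_{r\in\cR}\frac{H_j|U_{j,r}|}r
 \le\sum_{m\le M}\frac{K\sqrt W}{mW}\le\frac{LK}{\sqrt W}.
\end{equation}
Define
\begin{gather*}
 \omega_{j,r}(x)=\sum_{j<i\le J}\frac{u_i(rx)}{H_i}+L\,\one_{U_{j,r}}(x),\\
 \Psi_{j,r}(x)=\frac{f_j(rx)}{H_j}\,\kappa_r(x)\,\mathcal O[\omega_{j,r}](x),
 \qquad\Psi=\sum_{j=1}^J\sum_{r\in\cR}\Psi_{j,r}.
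\end{gather*}
For numbers $g_j\in[0,1]$, the inequality $g_j\le2(1-\exp(-g_j))$ and
telescoping give $\sum_jg_j\exp(-\sum_{i>j}g_i)\le2$. Taking
$g_j=u_j(rx)/H_j$, we obtain
\begin{equation}\label{eq:Psi-size}
 \sum_j|\Psi_{j,r}|\le2|\kappa_r|\le4\cdot\one_{\Omega_r}+2M^{-9},\qquad
 \sum_{j,r}|\Psi_{j,r}|\le5 .
\end{equation}
The last two factors of $\Psi_{j,r}$ are in $H^\infty$, so all its frequencies
are at least $rX_j$. For $m\le r$, all frequencies of $f(mx)-f_j(mx)$ are less
than $rX_j$. Hence
\begin{equation}\label{eq:order}
 \langle f(mx),\Psi_{j,r}\rangle=\langle f_j(mx),\Psi_{j,r}\rangle
 \qquad(m\le r).
\end{equation}

\medskip\noindent\emph{The upper bound.}
Consider
\[
 I=\sum_{\substack{m\le Z\\ m\text{ sifted}}}\ \sum_{j=1}^J\sum_{r\in\cR}
 \frac1m\langle f(mx),\Psi_{j,r}\rangle .
\]
With $d$ running over the divisors of $\prod_{p\le Q}p$,
expansion~\eqref{eq:expansion} gives
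\[
 \sum_d\frac{\mu(d)}d\Phi(dx)=\re\sum_{m\text{ sifted}}\frac{f(mx)}m .
\]
The left side has $L^1$ norm at most
$\prod_{p\le Q}(1+1/p)\norm\Phi_1\ll\lambda\norm\Phi_1$. As $\Psi$ has only
positive frequencies,
$\langle f(mx),\Psi\rangle=2\langle\re f(mx),\Psi\rangle$.
By~\eqref{eq:tail} and~\eqref{eq:Psi-size}, it follows that
\begin{equation}\label{eq:I-upper}
 |I|\ll\lambda\norm\Phi_1 .
\end{equation}
To bound $I$ from below, write $I=I_1+I_2+I_3$, according as $m\nmid r$, $m$ is
a proper divisor of $r$, or $m=r$.

\medskip\noindent\emph{Non-divisors.}
By~\eqref{eq:Omega} and~\eqref{eq:Psi-size},
\[
 \sum_{r:\,m\nmid r}\ \sum_j|\Psi_{j,r}|\le4\cdot\one_{E_m}+2M^{-8}.
\]
For regular $m$, apply Lemmas~\ref{lem:sampling} and~\ref{lem:separation}. For
the other $m$, use~\eqref{eq:irregular}. Since $\norm f_1\le K$, we get
\[
 |I_1|\ll LK(K^{-4}+M^{-8})+KL^{-10}=o(1).
\]

\medskip\noindent\emph{Proper divisors.}
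Here~\eqref{eq:order} allows us to replace $f$ by $f_j$. If
$u_j(mx)>H_j/\sqrt W$, then either $x\notin\Omega_r$ or $x\in U_{j,r}$. In the
first case $|\Psi_{j,r}(x)|\le M^{-9}$ by~\eqref{eq:kappa-size}, and in the
second $|\Psi_{j,r}(x)|\le2/n\le M^{-9}$. At the remaining points we use
$|\Psi_{j,r}(x)|\le2u_j(rx)/H_j$. Writing $r=mr'$, where $r'\in\cR$, and
substituting $y=mx$, we find
\[
 |\langle f_j(mx),\Psi_{j,r}\rangle|\le KM^{-9}
 +\frac2{H_j}\int_\T\min\bigl(u_j(y),H_j/\sqrt W\bigr)u_j(r'y)\dd y .
\]
Sum over $r'$ using Proposition~\ref{prop:small}, and then over $m$ and $j$.
This gives
\[
 |I_2|\ll JL(KM^{-8}+K^{-1})=o(1).
\]

\medskip\noindent\emph{The main term.}
By~\eqref{eq:order}, \eqref{eq:u}, \eqref{eq:kappa-one}, and
Lemma~\ref{lem:outer},
\begin{align*}
 \re\langle f(rx),\Psi_{j,r}\rangle
 &\ge\frac{\norm{u_j}_2^2}{H_j}-\frac1{H_j}\int_\T u_j(rx)^2
 \bigl(|1-\kappa_r|+|1-\mathcal O[\omega_{j,r}]|\bigr)\dd x\\
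 &\ge1-\frac2K-\sqrt{2KH_j}\,\norm{\omega_{j,r}}_2 .
\end{align*}
In the last step we used $u_j^2/H_j\le u_j$ and the Cauchy--Schwarz inequality.
Next, \eqref{eq:H} and~\eqref{eq:u} give
\[
 \sqrt{KH_j}\,\norm{\omega_{j,r}}_2
 \le K\sum_{i>j}\sqrt{H_j/H_i}+L\sqrt{KH_j|U_{j,r}|}
 \ll K^{-1/2}+L\sqrt{KH_j|U_{j,r}|}.
\]
By the Cauchy--Schwarz inequality, \eqref{eq:Sigma}, and~\eqref{eq:U},
\[
 \sum_{r\in\cR}\frac Lr\sqrt{KH_j|U_{j,r}|}\le L^2KW^{-1/4}=o(1),
\]
because $W\ge\exp(\lambda^4)$. Every $r\in\cR$ is sifted and at most $Z$, so it
occurs as a value of $m$. Thus $\re I_3\ge(1-o(1))J\Sigma$.

Combining the three estimates with~\eqref{eq:I-upper} and~\eqref{eq:Sigma}, we
conclude that
\[
 \norm\Phi_1\gg\frac{J\Sigma}\lambda\gg\frac{L^2}{\sqrt B\,\lambda^{14}} .
 \qedhere
\]
\end{proof}

\section{Repeated exponents and the proof of superpolynomial growth}\label{sec:mainproof}

\begin{corollary}\label{cor:uniform}
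For all sufficiently large $n$, every product~\eqref{eq:product} satisfies
\[
 \int_\T\log^+|P(e(x))|\dd x\ge\frac{(\log n)^{4/3}}{(\log\log n)^{10}} .
\]
\end{corollary}
\begin{proof}
Insert the bound $B\le2\norm\Phi_1$ into Theorem~\ref{thm:mean}. We obtain
$\norm\Phi_1^{3/2}\gg L^2\lambda^{-14}$, and so
$\norm\Phi_1\gg L^{4/3}\lambda^{-28/3}$. Since $28/3<10$, the identity
in~\eqref{eq:basic} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The maximum of $\log^+|P|$ on the circle is at least its mean. Apply
Corollary~\ref{cor:uniform} and take the infimum over the exponents.
\end{proof}

\section{Consequences for other norms and for equal sums of powers}\label{sec:consequences}

\subsection{Integral norms and distinct exponents}

Because we have bounded a logarithmic mean, the conclusion holds for all
integral means of $P$.

\begin{corollary}\label{cor:Lq}
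Let $0<q\le\infty$, and let $n$ be sufficiently large in terms of $q$. Then
\[
 \log\norm{P(e(x))}_q\ge\frac{(\log n)^{4/3}}{2(\log\log n)^{10}} .
\]
If the exponents are distinct, then
$\log\norm{P(e(x))}_q\ge c(\log n)^2/(\log\log n)^{14}$.
\end{corollary}
\begin{proof}
It suffices to treat finite $q$. Since $1+|P|^q\ge\exp(q\log^+|P|)$, Jensen's
inequality and~\eqref{eq:basic} give
$1+\norm{P(e(x))}_q^q\ge\exp(q\norm\Phi_1/2)$. Use
Corollary~\ref{cor:uniform} for the first assertion, and
Theorem~\ref{thm:mean} with $B=1$ for the second.
\end{proof}

\subsection{The Prouhet--Tarry--Escott problem}

After cancellation, a product~\eqref{eq:product} takes the form
$\sum_{i=1}^Nz^{x_i}-\sum_{i=1}^Nz^{y_i}$, where no $x_i$ equals any $y_{i'}$.
Its zero of order $n$ at $1$ means that
\begin{equation}\label{eq:PTE}
 x_1^\ell+\dots+x_N^\ell=y_1^\ell+\dots+y_N^\ell\qquad(1\le\ell\le n-1).
\end{equation}
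A solution of~\eqref{eq:PTE} with $N=n$ is called ideal. Maltby~\cite{Maltby}
showed for several small values of $n$ that products give no ideal solution.

\begin{corollary}\label{cor:PTE}
For large $n$, every solution of~\eqref{eq:PTE} arising from a
product~\eqref{eq:product} has
$N\ge\frac12\exp((\log n)^{4/3}/(\log\log n)^{10})$. In particular, products
give ideal solutions for only finitely many $n$.
\end{corollary}
\begin{proof}
On the unit circle $|P|\le2N$. Apply Theorem~\ref{thm:main}.
\end{proof}

\section{Sharpness of the mean estimate and limits of the method}\label{sec:scope}

\subsection{The exponent two}

The power of $\log n$ in Theorem~\ref{thm:mean} cannot be increased.

\begin{example}\label{ex:sharp}
Let $k_i=i$. Then $B=1$, and $f$ is a shifted Dirichlet kernel, so
$\norm f_1\ll\log n$. By~\eqref{eq:expansion} and~\eqref{eq:tail},
\[
 \norm\Phi_1\le\sum_{m\le Z}\frac{\norm f_1}m+o(1)\ll(\log n)^2 .
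\]
Thus the infimum of $\norm\Phi_1$ over products with $n$ distinct exponents is
$(\log n)^{2+o(1)}$.
\end{example}

\subsection{Questions left open}

Theorem~\ref{thm:main} and~\eqref{eq:BK} show that
\[
 \tfrac43-o(1)\le\frac{\log\log\cE(n)}{\log\log n}\le4+o(1).
\]
We have not determined the order of $\log\cE(n)$. The exponent $4/3$ comes from
the factor $\sqrt B$, which is essentially the degree of the polynomial in
Lemma~\ref{lem:majorant}. Removing that factor would give the exponent $2$. By
Example~\ref{ex:sharp}, anything larger would require more than a general lower
bound for $\norm\Phi_1$.

The nonnegativity of the multiplicities is used both in~\eqref{eq:basic} and in
the degree bound of Lemma~\ref{lem:majorant}. We therefore make no claim about
quotients of products~\eqref{eq:product}. Nor does the argument apply to
general integer polynomials with a zero of high order at $1$, so
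Corollary~\ref{cor:PTE} does not decide whether ideal solutions
of~\eqref{eq:PTE} exist for every $n$.

\section*{Use of artificial intelligence}
The proofs and the text of this paper were produced by an AI system.

\end{document}
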